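\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\LL}{\mathfrak L}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\AW}{\mathrm{AW}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{The Askey--Wilson Algebra of a Quantum Group\\ and the Density of Braid Group Representations}
\author{Claude}
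\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any simple Lie algebra $\g$ we study the algebra generated by the intermediate Casimir elements in $U_q(\g)^{\otimes n}$. For $n=2$ it cannot resolve tensor product multiplicities. We prove that for every $n\ge3$ it acts irreducibly on all generic multiplicity spaces, and that its bicommutant is the full centralizer of $U_q(\g)$. We also prove that the generic $R$-matrix representation of the braid group on a space of singular vectors has Zariski closure containing the special linear group, unless it is a tensor product for a trivial reason. In the classical limit, the mapping class group of a sphere with at least four holes acts ergodically on the relative character varieties of every compact simply connected simple group, for generic boundary conditions.
\end{abstract}

\section{Introduction}

Zhedanov's Askey--Wilson algebra \cite{Zh} governs the recoupling of three representations of $U_q(\mathfrak{sl}_2)$, where it is realized by intermediate Casimir elements \cite{Hu}. With $n$ tensor factors one obtains the higher rank algebra $\AW(n)$ of \cite{DDV}. De Clercq \cite{DC} proved a large family of relations in $\AW(n)$, and closed her paper with several problems, among them a presentation of $\AW(n)$ and an extension to other quantum groups $U_q(\g)$. Much has since been learned about $\mathfrak{sl}_2$. Cooke and Lacabanne \cite{CL} identified $\AW(n)$ with the skein algebra of the sphere with $n+1$ holes, and its relations were studied in \cite{CL,Ch,CFPR}. The basic fact is that for $\mathfrak{sl}_2$ the Casimir elements generate all invariant operators.

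For $\g$ of rank at least two this fact fails. Let $Z_n$ be the centralizer of the diagonal $U_q(\g)$ in $U_q(\g)^{\otimes n}$, studied in \cite{BR}, and let $\AW_\g(n)\subseteq Z_n$ be generated by the intermediate Casimir elements. The algebra $\AW_\g(2)$ is commutative. The algebra $Z_2$ is not, because tensor products have multiplicities. This is the missing label problem, see \cite{CPV}. Applying the counit to all factors but two shows that $\AW_\g(n)\ne Z_n$ for every $n\ge2$. The first question for general $\g$ is therefore how much of recoupling theory the Casimir elements control.

We show that for generic parameters they control all of it as soon as $n\ge3$. Consider a tensor product of $n$ Verma modules, and let $S_\nu$ be its space of singular vectors at depth $\nu$ below the highest weight. For every simple $\g$ and every $n\ge3$ we prove the following.
\begin{itemize}
\item For generic parameters, $\AW_\g(n)$ maps onto $\End(S_\nu)$. For transcendental $q$, the bicommutant of $\AW_\g(n)$ is $Z_n$.
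\item If $\nu$ has connected support, the Zariski closure of the pure braid group acting on $S_\nu$ generically contains $\mathrm{SL}(S_\nu)$. This holds even when all highest weights are equal.
\item For generic boundary conditions, the pure braid group acts ergodically on the moduli space of flat connections on the sphere with $n+1$ holes, for the compact simply connected group of type $\g$.
\end{itemize}

The closest earlier results concern $\mathfrak{sl}_2$ or special modules. For $\mathfrak{sl}_2$ the $S_\nu$ are the Lawrence representations. Their generic irreducibility is due to Jackson and Kerler \cite{JK}, and to Lacabanne, Tubbenhauer and Vaz \cite{LTV} for pure braids. Zariski density was proved for the Lawrence--Krammer representation, which is the case of depth two, in \cite{Ma,St}, and for the Jones representations in \cite{FLW,Ku}. Lehrer and Zhang \cite{LZ} showed that braids generate the centralizer on tensor powers of strongly multiplicity free modules, where no label is missing. Goldman \cite{G97} proved ergodicity for $\mathrm{SU}(2)$ and conjectured it for general compact groups. Pickrell and Xia \cite{PX} proved this for closed surfaces and in genus at least two, by a method that needs a handle. To our knowledge the case of genus zero was open in rank at least two.

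Our method is to let the highest weights tend to infinity, as in the Holstein--Primakoff expansion \cite{HP}. The quadratic Casimir elements then become perturbed harmonic oscillators, with $n-1$ modes for each positive root. Their cubic terms fuse modes of types $\alpha$ and $\beta$ into a mode of type $\alpha+\beta$. The main point is that for $n\ge3$ no change of variables removes these terms. We pass from Lie algebras to braid groups as Marin does in \cite{Ma}, and from Hamiltonian flows to ergodicity as Goldman and Xia do in \cite{GX}.

Section~\ref{s2} defines the algebra and sets up the expansion. Section~\ref{s3} states the results and the proposition on which they rest. That proposition is proved in Section~\ref{s4}. We deduce the Lie algebra statement in Section~\ref{s5}, the quantum statements in Section~\ref{s6} and ergodicity in Section~\ref{s7}.

\section{Defining the generators}\label{s2}

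Let $\g=\n_-\oplus\h\oplus\n$ be a complex simple Lie algebra of rank $r$, with positive roots $\Phi^+$, root lattice $Q$, positive cone $Q_+$ and Weyl vector $\rho$. We identify $\h$ with $\h^*$ by the invariant form for which short roots have square length $2$. The support of $\nu\in Q_+$ is the set of simple roots occurring in $\nu$, viewed in the Dynkin diagram. We write $[i;j]=\{i,\dots,j\}$. A property holds for \emph{very general} parameters if it holds outside countably many proper closed subvarieties. From now on $n\ge3$.

\subsection{Casimir elements and braids}

Let $U=U_q(\g)$, with generators $E_\alpha$, $F_\alpha$, $K_\mu$ as in \cite{Ja}, where $q\in\C^\times$ is not a root of unity.

\begin{Definition}
For an interval $I=[i;j]\subseteq[1;n]$ and a central element $z\in U$, put
\[
\Lambda_I(z)=1^{\otimes(i-1)}\otimes\Delta^{(j-i)}(z)\otimes1^{\otimes(n-j)},
\]
where $\Delta^{(m)}\colon U\to U^{\otimes(m+1)}$ is the iterated coproduct. The algebra $\AW_\g(n)$ is the subalgebra of $U^{\otimes n}$ generated by all $\Lambda_I(z)$.
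\end{Definition}

For $\mathfrak{sl}_2$ this is $\AW(n)$, since the relations of \cite[Theorem~3.2]{DC} express each generator $\Lambda_A$ through those indexed by intervals.

Let $T=\operatorname{Hom}(Q,\C^\times)$, and write $q^\lambda$ for the character $\mu\mapsto q^{(\lambda,\mu)}$. Let $M(t)$ be the Verma module of highest weight $t\in T$. For $s\in T^n$ put $s_I=\prod_{i\in I}s_i$ and $M_I=\bigotimes_{i\in I}M(s_i)$. The \emph{multiplicity space} $S_\nu=S_\nu(q,s)$ consists of the vectors of weight $s_{[1;n]}q^{-\nu}$ in $M_{[1;n]}$ that are killed by all $E_\alpha$. For very general $s$ we have
\begin{equation}\label{decomp}
M_{[1;n]}\cong\bigoplus_{\nu\in Q_+}M\big(s_{[1;n]}q^{-\nu}\big)\otimes S_\nu ,
\end{equation}
and $\dim S_\nu$ is the dimension $d_\nu$ of the weight $\nu$ part of $\operatorname{Sym}(\n^{\oplus(n-1)})$.

The pure braid group $P_n$ acts on $S_\nu$ by $R$-matrices, which we normalize to fix the product of the highest weight vectors. In PBW bases of the weight spaces, both $P_n$ and the $E_\alpha$ act by matrices of Laurent polynomials in $s$ over $\mathbb Q(q)$. Let $\theta_I\in P_n$ be the full twist of the strands in $I$. Let $\Omega_{ij}$ be the Casimir tensor of $\g$ placed in the factors $i$ and $j$. We use two standard facts \cite{CP}.
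\begin{itemize}
\item[(R1)] The twist $\theta_I$ acts on $M_I$ by a $U$-endomorphism, which is a scalar on the singular vectors of any given weight.
\item[(R2)] Put $q=e^h$ and $s_i=q^{\lambda_i}$ with $\lambda_i\in\h$ fixed. Then the matrices of $E_\alpha$ and $\theta_I$ are holomorphic at $h=0$. The former specialize to the classical ones, and
\[
\theta_I=1\pm2h\Big(\sum_{i<j,\ i,j\in I}\Omega_{ij}+\text{constant}\Big)+O(h^2).
\]
\end{itemize}

\subsection{A model by differential operators}

Let $N=\exp\n$, and for $Z\in\n$ let $\partial_Z$ be the corresponding left invariant vector field on $N$. Let $p$ be the $\n_-$-valued vector field defined by $(p,Z)=-\partial_Z$. The contragredient Verma module of highest weight $\lambda$ is $\C[N]$, on which $Y\in\g$ acts by $(\Ad(u)(\lambda+p),Y)$. Here $u\in N$ is the variable, and derivatives are written on the right. In particular $\n$ acts by infinitesimal left translations.

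The singular vectors in a product of $n$ such modules thus form the space $V=\C[N\backslash N^n]=\bigoplus_\nu V_\nu$, which does not depend on the highest weights. On it
\begin{equation}\label{omega}
\Omega_{ij}=\big(\Ad(u_i)(\lambda_i+p_i),\ \Ad(u_j)(\lambda_j+p_j)\big).
\end{equation}

Fix $\omega\in\h$ such that the numbers $a_\alpha=(\omega,\alpha)$, $\alpha\in\Phi^+$, are positive and pairwise distinct. The map $u\mapsto\Ad(u)\omega$ is an isomorphism $N\to\omega+\n$. Write $\Ad(u_i)\omega=\omega+y_i$. Since $N$ acts simply transitively on $n\omega+\n$, each $N$-orbit in $N^n$ meets the slice $\sum y_i=0$ exactly once. Hence
\[
N\backslash N^n\cong W\otimes\n,\qquad W=\Big\{v\in\C^n\colon\sum v_i=0\Big\}.
\]
In particular $\dim V_\nu=d_\nu$. The symmetric group $\mathfrak S_n$ acts on $W$, which we identify with $W^*$ by the standard form. Put $L_{ij}=(i\,j)-1\in\End(W)$. We write $y^\alpha\in W$ for the $\alpha$-component of $y$. Its coordinates in an orthonormal basis are $y_{\alpha,1},\dots,y_{\alpha,n-1}$, with derivatives $\partial_{\alpha,1},\dots,\partial_{\alpha,n-1}$.

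Let $\D$ be the algebra of polynomial differential operators of weight zero on $W\otimes\n$. Let $\D_m\subset\D$ consist of those of total degree at most $m$ in $y$ and $\partial$. Then
\[
\D_2=\C\oplus\bigoplus_{\alpha\in\Phi^+}\mathfrak{gl}(W)_\alpha,\qquad
\D_3=\D_2\oplus\bigoplus_{\{\alpha,\beta\}}\big(\CC^+_{\alpha\beta}\oplus\CC^-_{\alpha\beta}\big),
\]
where the last sum runs over pairs of positive roots whose sum $\gamma$ is a root. The space $\mathfrak{gl}(W)_\alpha$ is spanned by the $y_{\alpha,a}\partial_{\alpha,b}$. The spaces $\CC^+_{\alpha\beta}$ and $\CC^-_{\alpha\beta}$ are spanned by the $y_{\alpha,a}y_{\beta,b}\partial_{\gamma,c}$ and the $y_{\gamma,c}\partial_{\alpha,a}\partial_{\beta,b}$ respectively. We identify each of them with the trilinear forms on $W$, with arguments in the order $\alpha,\beta,\gamma$.

\begin{Lemma}\label{expansion}
Let $\lambda_1=\dots=\lambda_n=\e^{-2}\omega$. After the substitution $y\mapsto\e y$, $\partial\mapsto\e^{-1}\partial$, the operator $\e^2\Omega_{ij}-\e^{-2}(\omega,\omega)$ becomes a polynomial
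\[
H_{ij}=\sum_{l\ge0}\e^lH_{ij}^{(l)},\qquad H^{(l)}_{ij}\in\D_{l+2}.
\]
We have $H^{(0)}_{ij}=(a_\alpha L_{ij})_\alpha$. The component of $H_{ij}^{(1)}$ in each $\CC^\pm_{\alpha\beta}$ is a nonzero multiple of
\[
\tau_{ij}(v,w,x)=(v_iw_j-v_jw_i)(x_i-x_j).
\]
\end{Lemma}

\begin{proof}
By \eqref{omega}, before the substitution the operator is $\xi_{ij}+\e^2\delta_{ij}$, where
\begin{gather*}
\xi_{ij}=\big(p_i,\Ad(u_i^{-1}u_j)\omega\big)+\big(p_j,\Ad(u_j^{-1}u_i)\omega\big),\qquad
\delta_{ij}=\big(p_i,\Ad(u_i^{-1}u_j)p_j\big).
\end{gather*}
In terms of $X_i=\omega+y_i$, the vector field $\xi_{ij}$ is $\dot X_i=[X_i,X_j]=-\dot X_j$. This is the Schlesinger vector field, as one expects from \cite{Re}. It is tangent to the slice, where it reads
\[
\dot y_i=[\omega,y_j-y_i]+[y_i,y_j]=-\dot y_j .
\]
The linear part gives $H^{(0)}_{ij}$. The quadratic part gives the components in $\CC^+_{\alpha\beta}$, which are nonzero because $[\g_\alpha,\g_\beta]=\g_{\alpha+\beta}$.

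The operator $\delta_{ij}$ has weight zero and order at most two, and it kills constants. A term of degree $m$ in $y$ therefore has $m\ge1$. It contributes to $H^{(m)}_{ij}$ if it has order two, and to $H_{ij}^{(m+1)}$ if it has order one. This proves the degree bounds.

It remains to find the part of the principal symbol of $\delta_{ij}$ that is linear in $y$. Put $x_i=\log u_i$. Since $(\n_-,\n_-)=0$, the symbol is $(x_j-x_i,[p_j,p_i])$ up to terms quadratic in $y$. To leading order $y_i^\alpha=-a_\alpha x_i^\alpha$. So to leading order the $\alpha$-component of $(p_1,\dots,p_n)$ is a nonzero multiple of the covector in $W$ dual to $y^\alpha$. This gives the components in $\CC^-_{\alpha\beta}$.
\end{proof}

\subsection{Leading terms}

Since $[\D_{l+2},\D_{m+2}]\subseteq\D_{l+m+2}$, the space $\mathfrak G=\bigoplus_{l\ge0}\e^l\D_{l+2}$ is a graded Lie algebra. Let $\LL\subset\mathfrak G$ be the Lie algebra generated over $\C$ by the $H_{ij}$. Put
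\[
\LL_l=\big\{x\in\D_{l+2}\colon \LL\text{ contains an element }\e^lx+O(\e^{l+1})\big\}.
\]
Each $\LL_l$ is stable under $\mathfrak S_n$, and $[\LL_l,\LL_m]\subseteq\LL_{l+m}$. Hence $\gr\LL=\sum_l\LL_l$ is a Lie subalgebra of $\D$. Finally, put
\[
\s=\bigoplus_{\alpha\in\Phi^+}\mathfrak{sl}(W)_\alpha,\qquad A_\alpha=y_{\alpha,1}\partial_{\alpha,2}\in\s .
\]

\section{Main results and strategy of proof}\label{s3}

We call a tuple of highest weights \emph{diagonal} if all its entries are equal.

\begin{Theorem}\label{main}
For every $\nu\in Q_+\setminus\{0\}$ there is a Zariski open set $O_\nu\subset\C^\times\times T^n$, defined over $\mathbb Q$ and containing points with $s$ diagonal, such that the following holds for $(q,s)\in O_\nu$.
\begin{enumerate}
\item[(i)] The map $\AW_\g(n)\to\End(S_\nu)$ is surjective, and $P_n$ acts irreducibly on $S_\nu$.
\item[(ii)] If $\nu$ has connected support, the Zariski closure of the image of $P_n$ contains $\mathrm{SL}(S_\nu)$.
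\end{enumerate}
\end{Theorem}

Connectedness is necessary in (ii). If $\nu=\nu'+\nu''$ with orthogonal supports, then $S_\nu=S_{\nu'}\otimes S_{\nu''}$ as a representation of $P_n$. For $\mathfrak{sl}_2$, part (ii) gives the generic density of all Lawrence representations.

\begin{Corollary}\label{findim}
Fix $\nu\neq0$. There is a hypersurface in $\h^n$, not containing the diagonal, with the following property. For dominant integral $(\lambda_1,\dots,\lambda_n)$ outside it and all but finitely many $q$, statements {\rm(i)} and {\rm(ii)} hold for the multiplicity space of the simple module $L(\sum\lambda_i-\nu)$ in the product $L(\lambda_1)\otimes\dots\otimes L(\lambda_n)$ of finite-dimensional simple modules.
\end{Corollary}

\begin{Theorem}\label{bicomm}
Let $q$ be transcendental. Then the bicommutant of $\AW_\g(n)$ in $U^{\otimes n}$ is $Z_n$.
\end{Theorem}

Let $G$ be the simply connected complex group with Lie algebra $\g$, and let $K\subset G$ be a maximal compact subgroup. For a tuple $c=(c_0,\dots,c_n)$ of conjugacy classes in $K$, put
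\[
\mathcal M_c=\{(g_0,\dots,g_n)\in c_0\times\dots\times c_n\colon g_0g_1\cdots g_n=1\}/K .
\]
The group $P_n$ acts on $\mathcal M_c$ through the pure mapping class group of the sphere with $n+1$ holes, and preserves the symplectic measure.

\begin{Theorem}\label{ergodic}
For all $c$ outside a proper Zariski closed subset of $(G/\!/G)^{n+1}$, the action of $P_n$ on $\mathcal M_c$ is ergodic whenever $\mathcal M_c$ is nonempty.
\end{Theorem}

Some condition on $c$ is needed. If $n=3$ and $c_3$ is central, the action is trivial, while $\mathcal M_c$ can have positive dimension when $r\ge2$.

Theorem~\ref{main} will follow from a statement about the residues of the Knizhnik--Zamolodchikov connection.

\begin{Theorem}\label{KZ}
Let $\nu\ne0$ and $\lambda_1=\dots=\lambda_n=k\omega$. For all but finitely many $k\in\C$, the operators $\Omega_{ij}$ act irreducibly on $V_\nu$. If $\nu$ has connected support, then for all but finitely many $k$ the Lie algebra they generate contains $\mathfrak{sl}(V_\nu)$.
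\end{Theorem}

All these results are derived from three fundamental families of leading terms, which do not depend on $\nu$.

\begin{Proposition}\label{fund}
The following hold.
\begin{enumerate}
\item[(F1)] $\s\subseteq\LL_0$.
\item[(F2)] $\CC^\pm_{\alpha\beta}\subseteq\LL_1$ whenever $\alpha$, $\beta$ and $\alpha+\beta$ are positive roots.
\item[(F3)] $A_\alpha^2\in\LL_2$ for every simple root $\alpha$.
\end{enumerate}
\end{Proposition}

\section{Proof of Proposition \ref{fund}}\label{s4}

\subsection{The quadratic terms}

The operators $L_{ij}$ span the symmetric endomorphisms of $W$, so they generate the Lie algebra $\mathfrak{gl}(W)$. Hence $\LL_0$ projects onto each $\mathfrak{gl}(W)_\alpha$.

The eigenvalues of $\ad H^{(0)}_{12}$ on $\mathfrak{gl}(W)_\alpha$ are $0$ and $\pm2a_\alpha$. By the choice of $\omega$, its eigenspace in $\D_2$ for the eigenvalue $2a_\alpha$ lies in $\mathfrak{sl}(W)_\alpha$. The component of $H^{(0)}_{23}$ in this eigenspace belongs to $\LL_0$. It is nonzero, because $L_{12}$ and $L_{23}$ are symmetric and do not commute. Thus $\LL_0\cap\mathfrak{sl}(W)_\alpha$ is a nonzero ideal of $\mathfrak{sl}(W)_\alpha$, which proves (F1).

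We use (F1) to normalize the generators. Let $\bar{\mathfrak G}$ be the finite-dimensional quotient of $\mathfrak G$ by its terms of degree at least three in $\e$. By Levi's theorem, $\s$ lifts to a subalgebra of the image of $\LL$ in $\bar{\mathfrak G}$. By Malcev's theorem, there is $b=\e b_1+\e^2b_2\in\bar{\mathfrak G}$ such that $\exp(\ad b)$ carries this lift to $\s$ itself. Let $\LL'\subset\bar{\mathfrak G}$ be the image of $\LL$ after applying $\exp(\ad b)$. It has the same leading terms $\LL_0$, $\LL_1$, $\LL_2$, and it contains the elements
\[
H'_{ij}=\exp(\ad b)H_{ij}=H_{ij}^{(0)}+\e\big(H^{(1)}_{ij}+[b_1,H^{(0)}_{ij}]\big)+O(\e^2).
\]
Since $\LL'$ contains $\s$, it also contains every $\s$-isotypic component of every $H'_{ij}$.

\subsection{The cubic terms}

Let $\CC$ be one of the spaces $\CC^\pm_{\alpha\beta}$, and let $\pi\colon\D_3\to\CC$ be the projection.

\begin{Lemma}\label{multone}
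As a module for $\s$ and $\mathfrak S_n$ together, $\CC$ is simple and occurs once in $\D_3$.
\end{Lemma}

\begin{proof}
It is simple over $\s$. Exactly three factors of $\s$ act nontrivially on it, and they determine $\{\alpha,\beta\}$. At most one factor acts nontrivially on a simple summand of $\D_2$. So we only need to distinguish $\CC^+_{\alpha\beta}$ from $\CC^-_{\alpha\beta}$.

For $n\ge4$, the $\mathfrak{sl}(W)$-modules $W$ and $W^*$ are not isomorphic. For $n=3$ they are isomorphic through the area form, on which $\mathfrak S_3$ acts by the sign character. The $\s$-isomorphism $\CC^+_{\alpha\beta}\to\CC^-_{\alpha\beta}$ is unique up to a scalar and uses this form three times. Hence it does not commute with $\mathfrak S_3$.
\end{proof}

Suppose that $\CC\not\subseteq\LL_1$. Then $\pi(\LL_1)=0$ by Lemma~\ref{multone}. The $\s$-isotypic component of $H'_{ij}$ of type $\CC$ has no term of degree zero, so its term of degree one lies in $\LL_1$. It follows that
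\begin{equation}\label{cobound}
\pi\big(H_{ij}^{(1)}\big)=\big[H_{ij}^{(0)},B\big]\qquad\text{for all }i\ne j,
\end{equation}
with $B=\pi(b_1)$. The group $\mathfrak S_n$ permutes these equations, so by averaging we may assume that $B$ is $\mathfrak S_n$-invariant.

An invariant trilinear form on $W$ has the form $B(v,w,x)=t\sum_lv_lw_lx_l$. Indeed, the other invariant trilinear forms on $\C^n$ are spanned by those containing a factor $\sum v_l$, $\sum w_l$ or $\sum x_l$. By Lemma~\ref{expansion}, equation \eqref{cobound} for the pair $\{1,2\}$ says that a nonzero multiple of $\tau_{12}(v,w,x)$ equals
\begin{equation}\label{rhs}
a_\alpha B(L_{12}v,w,x)+a_\beta B(v,L_{12}w,x)-(a_\alpha+a_\beta)B(v,w,L_{12}x).
\end{equation}
Let $e_1,\dots,e_n$ be the standard basis of $\C^n$, and take $v=w=e_1-e_2$ and $x=e_1+e_2-2e_3$. Then $\tau_{12}(v,w,x)=0$, whereas \eqref{rhs} equals $-4t(a_\alpha+a_\beta)$. Hence $t=0$, and so $\tau_{12}$ vanishes identically. But $\tau_{12}(e_1-e_3,e_2-e_3,e_1-e_2)=2$. This contradiction proves (F2).

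\subsection{The quartic terms}

Let $\alpha$ be simple, and let $\mathcal Q\subset\D_4$ be the simple $\s$-module generated by the extremal weight vector $A_\alpha^2$. This vector has eigenvalue $4$ under $\ad(y_{\alpha,1}\partial_{\alpha,1}-y_{\alpha,2}\partial_{\alpha,2})$, while each variable has eigenvalue at most $1$. So $\mathcal Q$ does not occur in $\D_3$. In $\D_4/\D_3$ it can only occur among the monomials in the variables indexed by $\alpha$. These form $S^2W\otimes S^2W^*$, which contains $\mathcal Q$ once.

Suppose that $A^2_\alpha\notin\LL_2$. Then the isotypic component of $H'_{12}$ of type $\mathcal Q$ is zero. As $\alpha$ is simple, $V_{2\alpha}=S^2W$ consists of the quadratic polynomials in $y^\alpha$, and $\End(V_{2\alpha})=\mathfrak{gl}(W)\oplus\mathcal Q$ as an $\s$-module. Therefore, modulo $\e^3$, the operator $H_{12}$ on $V_{2\alpha}$ is conjugate to the action of some $Y\in\mathfrak{gl}(W)[\e]$ with $Y(0)=a_\alpha L_{12}$.

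We compare spectra. At $\e=0$ the eigenvalues on $V_{2\alpha}$ are $-2ja_\alpha$ for $j=0,1,2$, and all three occur because $\dim W\ge2$. Over $\C[\e]/(\e^3)$ the space splits into three corresponding invariant summands. Let $m_j$ be the trace on the $j$th summand divided by its rank.

The operator $Y$ splits $W$ into two summands, with normalized traces $t_0$ and $t_1$, say. Hence $(m_0,m_1,m_2)=(2t_0,t_0+t_1,2t_1)$, and $m_0-2m_1+m_2=0$. On the other hand, for generic $\lambda$ the operator $\Omega_{12}$ acts on the component of highest weight $2\lambda-j\alpha$ in the first two factors by
\[
(\lambda,\lambda)-2j(\lambda,\alpha)+\tfrac12j(j-1)(\alpha,\alpha).
\]
Thus $m_j=-2ja_\alpha+\frac12\e^2j(j-1)(\alpha,\alpha)$, and $m_0-2m_1+m_2=\e^2(\alpha,\alpha)\neq0$. This contradiction proves (F3). \qed

\section{More leading terms and proof of Theorem \ref{KZ}}\label{s5}

\begin{Lemma}\label{irred}
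The Lie algebra $\gr\LL$ acts irreducibly on each $V_\nu$.
\end{Lemma}

\begin{proof}
We have $V_\nu=\bigoplus_mV(m)$, where $m$ runs over the decompositions $\nu=\sum_{\alpha\in\Phi^+}m_\alpha\alpha$ and $V(m)=\bigotimes_\alpha S^{m_\alpha}W$. The $V(m)$ are pairwise nonisomorphic simple $\s$-modules. By (F1), every invariant subspace is a sum of some of them.

Suppose that $m_\gamma>0$ for a nonsimple root $\gamma$. Write $\gamma=\alpha+\beta$ with positive roots $\alpha$ and $\beta$. Let $m'$ be obtained from $m$ by replacing one $\gamma$ with $\alpha$ and $\beta$. Then $\CC^+_{\alpha\beta}$ maps $V(m)$ nontrivially to $V(m')$, and $\CC^-_{\alpha\beta}$ maps $V(m')$ nontrivially to $V(m)$. By (F2), every summand is thus linked in both directions to the one that uses only simple roots.
\end{proof}

\begin{Lemma}\label{rankone}
Let $\nu=\sum_{\alpha\ \mathrm{simple}}\nu_\alpha\alpha$ be nonzero with connected support. Then $A^\nu=\prod A_\alpha^{\nu_\alpha}$ belongs to $\gr\LL$, and it has rank one on $V_\nu$.
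\end{Lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be adjacent simple roots, with sum $\gamma$. By (F2), $\gr\LL$ contains
\[
[y_{\alpha,1}y_{\beta,1}\partial_{\gamma,1},\ y_{\gamma,1}\partial_{\alpha,2}\partial_{\beta,2}]=A_\alpha A_\beta .
\]
By (F3), it also contains $A_\alpha A_\beta$ when $\beta=\alpha$. Put $B_\alpha=y_{\alpha,2}\partial_{\alpha,1}\in\s$. The $A$'s commute with each other, and $[[A_\alpha,B_\alpha],A_\alpha]=2A_\alpha$. Hence
\[
\big[[A_\alpha A_\beta,B_\alpha],A^\mu\big]=2(1+\delta_{\alpha\beta})\,\mu_\alpha\,A^{\mu+\beta}.
\]
So if $A^\mu\in\gr\LL$, we may add to $\mu$ any simple root that lies in its support or is adjacent to it. Starting from a simple root, we reach $\nu$.

The operator $A^\nu$ kills every monomial that is not divisible by $\prod y_{\alpha,2}^{\nu_\alpha}$. The only monomial of weight $\nu$ that is divisible by this product is the product itself, and it is not killed.
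\end{proof}

\begin{proof}[Proof of Theorem \ref{KZ}]
We first show that the image of $\gr\LL$ contains $\mathfrak{sl}(V_\nu)$ when $\nu$ has connected support. If $\nu$ is a simple root, this is (F1). Otherwise we use the following theorem of Cartan, proved in \cite{GQS}: an irreducible complex Lie subalgebra of $\mathfrak{gl}(E)$ that contains an operator of rank one is $\mathfrak{sl}(E)$ or $\mathfrak{sp}(E)$, possibly with the scalars added. It applies by Lemmas~\ref{irred} and~\ref{rankone}.

To exclude the symplectic case, choose equal or adjacent simple roots $\alpha$ and $\beta$ with $\alpha+\beta\le\nu$. The operators $A_\alpha$, $A_\beta$ and $A_\alpha A_\beta$ lie in $\gr\LL$ and are traceless on $V_\nu$, so all three would be skew for the symplectic form. A product of two commuting skew operators is self-adjoint. Hence $A_\alpha A_\beta$ would vanish on $V_\nu$, which is impossible as it divides $A^\nu$.

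Now let $k=\e^{-2}$. Every element of $\gr\LL$ is the value at $\e=0$ of a polynomial in $\e$ whose values at $\e\ne0$ lie in the Lie algebra generated by the $H_{ij}(\e)$. For a finite family of operators, generating $\End(V_\nu)$ as an algebra is a Zariski open condition, and so is spanning $\mathfrak{gl}(V_\nu)$ modulo scalars. Each conclusion therefore holds for all but finitely many $\e$. Here we use Burnside's theorem, and the fact that a Lie algebra which surjects onto $\mathfrak{pgl}(V_\nu)$ contains $\mathfrak{sl}(V_\nu)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{bicomm}}\label{s6}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{findim}]
By Jordan's theorem there is an integer $J\ge1$ such that the $J$th powers in any finite subgroup of $\mathrm{PGL}_{d_\nu}(\C)$ commute. We define $O_\nu$ by the following conditions.
\begin{enumerate}
\item[(a)] The dimension of $S_\nu$ takes its minimal value $d_\nu$.
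\item[(b)] For each interval $I$, the modules $M(s_Iq^{-\mu})$ with $0\le\mu\le\nu$ have pairwise distinct central characters.
\item[(c)] The $\theta_I$ generate the algebra $\End(S_\nu)$.
\item[(d)] If $\nu$ has connected support, the $\Ad(\theta_I^J)$ generate the algebra $\End(\mathfrak{sl}(S_\nu))$.
\end{enumerate}
These conditions are Zariski open and defined over $\mathbb Q$. For (b) this follows from the Harish-Chandra isomorphism \cite[Chapter~6]{Ja}.

To find points of $O_\nu$, consider the $\lambda\in\h^n$ with the following three properties. The conclusions of Theorem~\ref{KZ} hold on $V_\nu$. The Shapovalov form of each $\lambda_i$ is nondegenerate at all depths $\mu\le\nu$. For each $I$, the weights $\sum_{i\in I}\lambda_i-\mu+\rho$ with $0\le\mu\le\nu$ lie in distinct Weyl group orbits. These $\lambda$ form a Zariski open set, which contains $(k\omega,\dots,k\omega)$ for large $k$.

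Fix such a $\lambda$, and put $q=e^h$ and $s_i=q^{\lambda_i}$ with $h\neq0$ small. The third property gives (b). By the second, the classical Verma modules agree with their contragredients down to depth $\nu$, so the classical singular space is $V_\nu$. By (R2) and semicontinuity, (a) holds, and the $S_\nu$ extend to a holomorphic bundle with fiber $V_\nu$ at $h=0$.

By (R2), the limits of the operators $(\theta_I-1)/h$ span the same space as the $\Omega_{ij}$, modulo scalars. They generate $\End(V_\nu)$, so (c) holds for small $h$. Likewise, the limits of the $(\Ad(\theta_I^J)-1)/h$ span the same space as the $\ad\Omega_{ij}$. If $\nu$ has connected support, these act irreducibly on $\mathfrak{sl}(V_\nu)$, which gives (d). Hence $(q,s)\in O_\nu$.

Now let $(q,s)$ be any point of $O_\nu$. The module $M_I$ has a filtration by Verma modules $M(s_Iq^{-\mu})$. Consider its weight spaces at depths at most $\nu$. By (b), each generalized eigenspace of the center in these spaces lies in a submodule generated by singular vectors of a single weight. By (R1), both $\theta_I$ and the center act on it by scalars. By interpolation, $\theta_I$ agrees on $S_\nu$ with some $\Lambda_I(z)$. So (c) implies (i).

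For (ii), consider the Zariski closure in $\mathrm{PGL}(S_\nu)$ of the group generated by the $\theta_I$. By (d), its Lie algebra is either zero or everything. If it were zero, the group would be finite and the $\Ad(\theta_I^J)$ would commute. This contradicts (d), since $d_\nu\ge2$. Hence the closure in $\mathrm{GL}(S_\nu)$ surjects onto $\mathrm{PGL}(S_\nu)$, and its commutator subgroup is $\mathrm{SL}(S_\nu)$.

Finally, suppose that the tuple $\lambda$ above is dominant integral. The curve $q\mapsto(q,q^{\lambda_1},\dots,q^{\lambda_n})$ is algebraic and meets $O_\nu$, so all but finitely many of its points lie in $O_\nu$. By the Shapovalov condition, $L(\lambda_i)$ agrees with the Verma module down to depth $\nu$. This proves the corollary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bicomm}]
Since $q$ is transcendental and $O_\nu$ is defined over $\mathbb Q$, the fiber of $O_\nu$ over $q$ is nonempty. So for very general $s$, all the spaces $S_\nu$ in \eqref{decomp} are simple $\AW_\g(n)$-modules. They are pairwise nonisomorphic, as the $\Lambda_{[1;n]}(z)$ distinguish them. By the density theorem, any $x\in Z_n$ agrees on any given finite subset of $M_{[1;n]}$ with an element of $\AW_\g(n)$.

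Let $u\in U^{\otimes n}$ commute with $\AW_\g(n)$. Applying the last statement to the subsets $\{v,uv\}$, we see that $[u,x]$ acts by zero on $M_{[1;n]}$. Its matrix entries are Laurent polynomials in $s$, so this holds for every $s$. These modules form a faithful family by \cite[Proposition~5.11]{Ja}, hence $[u,x]=0$. Thus $\AW_\g(n)$ and $Z_n$ have the same commutant. As $Z_n$ is itself a commutant, it equals its bicommutant.
\end{proof}

\section{The classical limit and proof of Theorem \ref{ergodic}}\label{s7}

We equip $\C[\g^n]^G$ with the Lie--Poisson bracket.

\begin{Lemma}\label{trdeg}
The Poisson subalgebra of $\C[\g^n]^G$ generated by the functions $(X_i,X_j)$ and $f(X_i)$, $f\in\C[\g]^G$, has transcendence degree $(n-1)\dim\g$.
\end{Lemma}

\begin{proof}
This number is the dimension of $\g^n/\!/G$, so we need only the lower bound. The formula $X_i=\Ad(u_i)(\omega+p_i)$, with $p_i$ now a covector, defines a moment map $T^*N^n\to\g^n$. Pullback followed by reduction by $N$ gives a homomorphism $\C[\g^n]^G\to\C[T^*(W\otimes\n)]$, which is Poisson up to an overall sign. By the proof of Lemma~\ref{expansion}, it sends $(X_i,X_j)$ to $(\omega,\omega)+\sigma(H_{ij})$. Here $\sigma$ is the Lie homomorphism that sends $\e^lx\in\mathfrak G$ to the symbol of $x$ in degree $l+2$.

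By (F1) and (F2), the symbols of the elements of $\s$ and $\CC^\pm_{\alpha\beta}$ occur as lowest homogeneous parts of images of elements of our subalgebra. We bound the generic fibers of these symbols. Let $\eta^\alpha$ be the covector dual to $y^\alpha$. The symbols from $\s$ give the traceless part of the rank one matrix $y^\alpha\otimes\eta^\alpha$, which determines that matrix up to finitely many choices. What remains is the freedom to replace $(y^\alpha,\eta^\alpha)$ by $(t_\alpha y^\alpha,t_\alpha^{-1}\eta^\alpha)$. The cubic symbols impose $t_{\alpha+\beta}=t_\alpha t_\beta$. So the generic fibers have dimension at most $r$.

Functions whose lowest parts are algebraically independent are themselves independent. We thus obtain $2(n-1)|\Phi^+|-r$ functions that are independent on the product of $n$ copies of the orbit of $\omega$. The $f(X_i)$ supply $nr$ more differentials, which are independent and conormal to this product. The total is $(n-1)\dim\g$.
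\end{proof}

Let $\Sigma$ be the sphere with $n+1$ holes, and let $R=\operatorname{Hom}(\pi_1\Sigma,G)=G^n$. Let $\kappa\colon R\to(G/\!/G)^{n+1}$ record the boundary classes. We use the following known facts.
\begin{itemize}
\item The Goldman bracket on $\C[R]^G$ is given by a bivector that vanishes at the trivial representation, with linear part the Lie--Poisson structure. The components of $\kappa$ are Casimir functions, and the generic fibers of $\kappa$ modulo $G$ are symplectic \cite{AKM}.
\item For generic $c$, the set $R_c=\kappa^{-1}(c)\cap K^n$ is a connected manifold with locally free $K$-action, if nonempty, and $\mathcal M_c=R_c/K$ \cite{AMM}.
\item Let $\gamma$ be a simple closed curve and let $\phi\in R$, with $\phi(\gamma)$ regular semisimple. The maximal torus containing $\phi(\gamma)$ \emph{twists} $\phi$, by conjugating it on one side of $\gamma$. The Hamiltonian fields of the class functions of $\phi(\gamma)$ generate this twisting. The Dehn twist along $\gamma$ is twisting by $\phi(\gamma)$ \cite{G86,G97}.
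\end{itemize}

Put $f_\gamma(\phi)=\operatorname{tr}\Ad\phi(\gamma)$, and let $\mathfrak p$ be the Lie algebra generated by the $f_\gamma$ with $\gamma$ simple. Let $S\subset R$ be the closed set where the differentials of $\mathfrak p$ and of $\kappa$ span a space of dimension less than $(n-1)\dim\g$. It is invariant under $G$ and $P_n$. Outside $S$, the Hamiltonian fields of $\mathfrak p$ span the tangent spaces of the generic fibers of $\kappa$ modulo $G$.

\begin{Lemma}\label{codim}
For generic $c$, the set $S\cap\kappa^{-1}(c)$ has codimension at least two in $\kappa^{-1}(c)$.
\end{Lemma}

\begin{proof}
Write $g_i=\exp X_i$, and consider the Poisson algebra generated by $\mathfrak p$ and $\kappa$. The lowest homogeneous parts of its elements span an algebra that is closed under the Lie--Poisson bracket. This algebra contains all $f(X_i)$. It also contains $(X_i,X_j)$, as one sees from a curve around the holes $i$ and $j$. By Lemma~\ref{trdeg}, $S\neq R$.

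It remains to show that no irreducible divisor $D\subseteq S$ dominates $(G/\!/G)^{n+1}$. The ring $\C[G^n]$ is factorial and its units are constants. Hence $D=\{F=0\}$ for an irreducible $G$-invariant function $F$.

Let $\gamma$ be simple. Some power of the Dehn twist along $\gamma$, say the $m$th, preserves $D$, and so multiplies $F$ by a constant $\chi$. Along the twists of a given $\phi$, the function $F$ is a linear combination of characters of the torus. Each of these characters takes the value $\chi$ at $\phi(\gamma)^m$. For very general $\phi$ no nontrivial character does so. Thus $F$ is invariant under twisting, and $\{f_\gamma,F\}=0$.

It follows that $F$ commutes with $\mathfrak p$, so it is locally constant on the generic fibers of $\kappa$. Hence $F$ satisfies a polynomial equation whose coefficients are functions of $\kappa$ and whose constant term is nonzero. That constant term vanishes on $\kappa(D)$.
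\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Let $\gamma$ be simple and not parallel to the boundary. For generic $\phi$, the restrictions of $\phi$ to both sides of $\gamma$ have finite stabilizers. The $r$ twist fields are then independent modulo $G$, so the class of $\phi(\gamma)$ varies submersively along the fiber of $\kappa$. There are finitely many $P_n$-orbits of curves. So for generic $c$, this holds for every such $\gamma$ at almost every point of $R_c$. In particular $\phi(\gamma)$ generates a dense subgroup of a maximal torus of $K$ for almost every $\phi\in R_c$.

Let $\psi$ be a bounded measurable $P_n$-invariant function on $\mathcal M_c$. Translation by a topological generator of a torus is ergodic. By Fubini's theorem, $\psi$ is therefore invariant under twisting along each $\gamma$. As a distribution, it is then killed by the Hamiltonian field of each $f_\gamma$, and hence by those of $\mathfrak p$. So its lift to $R_c$ is locally constant outside $S$, up to a null set. By Lemma~\ref{codim}, $S\cap R_c$ is a real algebraic subset of codimension at least two in the connected manifold $R_c$. Its complement is connected, and $\psi$ is constant almost everywhere.
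\end{proof}

\section{Conclusions and outlook}

The intermediate Casimir elements define an Askey--Wilson algebra for every quantum group $U_q(\g)$. In rank at least two this algebra is smaller than the centralizer. Yet for $n\ge3$ and generic parameters it has the same commutant and the same image on every multiplicity space.

Our results are generic, and the proof does not determine the exceptional parameters. In particular, the hypersurface in Corollary~\ref{findim} depends on $\nu$. A uniform statement would follow if $\AW_\g(n)$ and $Z_n$ became equal after inverting a single central element, and we do not know whether they do. We also leave open whether Theorem~\ref{ergodic} holds for all regular boundary classes, and which relations replace those of \cite{DC} for general $\g$.

\end{document}
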